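\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LCD}{LCD}

\title{Smallest gaps between eigenvalues of real asymmetric random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the smallest distance $\delta_N$ between two eigenvalues of an $N\times N$ matrix with real i.i.d.\ subgaussian entries of mean zero and variance $1/N$. We prove that $\PP(N^{3/4}\delta_N>s)\to\exp(-s^2/\sqrt{2\pi}-s^4/8)$, and that the close pairs of eigenvalues are asymptotically Poisson. No smoothness or moment matching is assumed, so random sign matrices are included. The quadratic term comes from the real axis and is new even for Gaussian entries. In the Gaussian case we use the rapid decay of a Pfaffian kernel to show that close pairs are weakly dependent. We then transfer the resulting moment asymptotics to general entries, by proving universality of the correlation functions at every resolution down to $N^{-1+\epsilon}$.
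\end{abstract}

\maketitle

\section{Introduction and main results}
How close are the two closest eigenvalues of a large random matrix? For the classical Hermitian and unitary ensembles the answer is due to Vinson \cite{V01}, Ben Arous and Bourgade \cite{BB13}, and Feng, Tian and Wei \cite{FTW19}. Bourgade \cite{B22} proved universality for Wigner matrices with smooth entries, and Zhang \cite{Z25} treated complex Hermitian matrices whose entries take sufficiently many values.

Much less is known for asymmetric matrices. Shi and Jiang \cite{SJ12} solved the problem for complex Gaussian entries. For real Gaussian entries, that is for the real Ginibre ensemble (GinOE), Lopatto and Meeker \cite{LM26} found the smallest gaps inside a compact subset of the open upper half disc, and left open the case of regions meeting the real axis. For general i.i.d.\ entries, and in particular for random signs, the available results are the inverse polynomial lower bounds of Ge \cite{G17} and of Luh and O'Rourke \cite{LO21}; see also \cite{BGKS20} for entries with a density. To our knowledge the order of magnitude of the smallest gap of a random sign matrix was unknown, and its limit law was unknown even for the GinOE. In this paper we settle both questions.

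\subsection{The smallest gap and the process of close pairs}
Let $\xi$ be a real random variable with mean zero, variance one and $\E e^{c\xi^2}<\infty$ for some $c>0$. Let $X=N^{-\frac12}(\xi_{ij})_{i,j=1}^N$, where the $\xi_{ij}$ are independent copies of $\xi$. We denote the eigenvalues of $X$, repeated according to multiplicity, by $\lambda_1,\ldots,\lambda_N$ and put $\delta_N=\min_{p\neq q}|\lambda_p-\lambda_q|$. When $\xi$ is Gaussian we write $G$ in place of $X$. The dimension $N$ may have either parity.

\begin{theorem}\label{th:gap}
For every $s\geq0$ we have
\begin{equation}\label{gaplaw}
\lim_{N\to\infty}\PP\big(N^{\frac34}\delta_N>s\big)=\exp\left(-\frac{s^2}{\sqrt{2\pi}}-\frac{s^4}{8}\right).
\end{equation}
\end{theorem}

The quartic term agrees with the intensity found in \cite{LM26}. The quadratic term is produced by the eigenvalues on or near the real axis. There are only about $\sqrt N$ of these, but they repel each other more weakly, and their smallest gap has the same order $N^{-\frac34}$. To describe both mechanisms, we record the midpoint and the squared difference of each pair,
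\begin{equation}
\Xi_N=\sum_{p<q}\delta_{(\mu_{pq},\omega_{pq})},\qquad \mu_{pq}=\frac{\lambda_p+\lambda_q}{2},\qquad \omega_{pq}=N^{\frac32}(\lambda_p-\lambda_q)^2.
\end{equation}

\begin{theorem}\label{th:poisson}
Let $\mathcal P_\R$ and $\mathcal P_\C$ be independent Poisson processes, on $[-1,1]\times\R$ and on $\{|\mu|<1,\ \mathrm{Im}\,\mu>0\}\times\C$, with constant intensities $\frac{1}{4\sqrt{2\pi}}$ and $\frac{1}{4\pi^2}$ respectively. Then we have the convergence in distribution of point processes on $\C^2$,
\begin{equation}
\Xi_N\overset{d}{\longrightarrow}\Xi:=\mathcal P_\R+\mathcal P_\C+\overline{\mathcal P_\C},\qquad N\to\infty,
\end{equation}
where the bar denotes complex conjugation of both coordinates. For $\phi\in C_c^\infty(\C^2)$, all moments of $\Xi_N(\phi)$ converge to those of $\Xi(\phi)$.
\end{theorem}

The process $\Xi_N$ is invariant under conjugation and $\Xi$ has no multiple points. So an atom of $\Xi_N$ that approximates an atom of $\mathcal P_\R$ is itself real. It represents two real eigenvalues if $\omega>0$ and a conjugate pair if $\omega<0$. In particular the smallest gap is attained by one of these two kinds of pair with limiting probability $e^{1/\pi}\erfc(\pi^{-1/2})\approx0.58$, the two kinds being equally likely.

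\subsection{Correlation decay in the Gaussian case}
Our starting point is an idea of FitzGerald and Simm \cite{FS23}, who proved central limit theorems for the real eigenvalues of products of GinOE matrices. They observed that uniform decay of a Pfaffian kernel makes the correlation functions factorise over distant groups of points, and that this clustering controls moments of every order. For zeros of Gaussian analytic functions such an approach had been developed in \cite{NS12}. We apply the idea to close pairs. As these are rare, clustering now leads to a Poisson limit.

It is convenient here to work with $\sqrt N G$. A \emph{configuration} is a finite set $\zeta=\{\zeta_1,\ldots,\zeta_m\}\subset\C$ that is invariant under conjugation. Let $\rho_N(\zeta)$ be the correlation function of the eigenvalues of $\sqrt NG$, with respect to Lebesgue measure for the real points and for the points in the upper half plane. Fix $R>1$ and put
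\begin{equation}
r_N=RN^{-\frac14},\qquad \Delta_*(\zeta)=\prod_{a<b}\min(1,|\zeta_a-\zeta_b|).
\end{equation}
A \emph{doublet} of width $h\leq r_N$ is a configuration of one of three kinds: two real points at distance $h$, two conjugate points at distance $h$, or two points of the upper half plane at distance $h$ together with their conjugates. We give it the weight $\varrho=\frac{h}{2\sqrt{2\pi}}$, $\frac{h}{\sqrt{2\pi}}$ or $\frac{h^2}{\pi^2}$ respectively.

\begin{theorem}[Clustering]\label{th:cluster}
The following hold uniformly over configurations of bounded size in the disc $|z|\leq R\sqrt N$.

\textup{(i)} Suppose that all but $b$ of the real points of $\zeta$ are grouped into disjoint pairs at distance at most $1$. Then $\rho_N(\zeta)\leq CN^{\frac b4}\Delta_*(\zeta)$. If $b=0$ and some point has modulus at least $\sqrt N+3\log N$, then $\rho_N(\zeta)=O(e^{-c\log^2N})$.

\textup{(ii)} Suppose that $\zeta$ is a union of doublets $\zeta^{(j)}$ in $|z|\leq\sqrt N-\log N$ at mutual distances at least $\log N$, and that those of the third kind are at distance at least $\log N$ from $\R$. Then
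\begin{equation}\label{factor}
\rho_N(\zeta)=(1+o(1))\prod_j\varrho(\zeta^{(j)})+O(e^{-c\log^2N}).
\end{equation}
\end{theorem}

\subsection{Universality below the eigenvalue spacing}
At the scale $N^{-\frac12}$ of the typical spacing, universality was proved under four matching moments in \cite{TV15}, and without this assumption in \cite{CES21,MO24,O24,DY24}. These results do not reach the scale $N^{-\frac34}$. Heuristically, resampling a single entry already changes $\delta_N$ by an amount comparable to itself, which obstructs the usual replacement of entries one at a time.

Fix $k\geq1$ and $0<\sigma\leq\frac12$, and put $\eta=N^{-1+\sigma}$. For $f:\C^k\to\R$ define
\begin{equation}
F_f(X)=\sum_{p_1,\ldots,p_k\ \mathrm{distinct}}f(\lambda_{p_1},\ldots,\lambda_{p_k}).
\end{equation}
Let $S=S_N$ be a subset of a fixed ball in $\C^k$, let $S^{(u)}$ be its closed $u\eta$-neighbourhood, and let $\cN_u$ be the statistic $F_f$ with $f$ the indicator function of $S^{(u)}$. We call $f=f_N$ \emph{admissible} if it is smooth, is supported in $S^{(u)}$ for some fixed $u$, and satisfies $\|\nabla^jf\|_\infty=O(\eta^{-j})$ for each $j\geq0$.

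\begin{theorem}\label{th:compare}
Suppose that $\E\,\cN_u(G)=O(\Theta)$ for each fixed $u$, where $\Theta=\Theta_N\geq N^{-A}$ for some constant $A>0$. Then for every admissible $f$ and every $\epsilon>0$,
\begin{equation}
\E F_f(X)-\E F_f(G)=O(N^{-\sigma+\epsilon}\,\Theta).
\end{equation}
\end{theorem}

For Theorem \ref{th:poisson} we will take $\sigma=\frac14$ and $\Theta=1$. The proof of Theorem \ref{th:compare} rests on two observations. The first is that the \emph{expectation} of any derivative of $F_f$ with respect to the entries is bounded by a power of $N$ that does not depend on the order of the derivative. Indeed, a shift of finitely many entries can be absorbed into finitely many linear forms in the rows, and these forms have a smooth joint law. For discrete entries this uses the least common denominator method of Rudelson and Vershynin \cite{RV08,RV09}. A Gaussian comparison for a single linear form at very small scales also appears in the work of Sah, Sahasrabudhe and Sawhney on the least singular value \cite{SSS25}.

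This bound justifies the cumulant expansion \cite{KKP96} to all orders. The second observation is that the invariance of $F_f$ under orthogonal conjugation makes the third cumulant negligible, and converts the fourth into a differential operator in the eigenvalues whose effect has relative size $(N\eta)^{-1}$. Gains from indices of odd degree are familiar in resolvent expansions, see \textit{e.g.}\ \cite{Y14}, and orthogonal invariants are used in a related spirit in \cite{KMW24}. We expect the method to extend to complex entries and to products of matrices, but we do not prove this here.

The remaining sections are arranged as follows. Section \ref{se:gauss} proves Theorem \ref{th:cluster} and the Gaussian case of Theorem \ref{th:poisson}. Section \ref{se:smooth} establishes the bound on expected derivatives. In Section \ref{se:compare} we prove Theorem \ref{th:compare} and deduce Theorems \ref{th:gap} and \ref{th:poisson}. Two auxiliary lemmas are left to the Appendix. The letters $C,c$ denote positive constants independent of $N$, which may depend on the law of $\xi$ and on all fixed parameters.

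\section{Clustering and Poisson statistics in the Gaussian case}\label{se:gauss}
In this section we prove Theorem \ref{th:cluster} and use it to compute the factorial moments of close pairs.

\subsection{Preliminaries and kernel estimates}
Let $P_n$ be the characteristic polynomial of an $n\times n$ matrix of independent standard real Gaussians, let $\Delta(\zeta)=\prod_{a<b}(\zeta_b-\zeta_a)$, and put
\[
w(z)=|e^{-z^2/2}|\,\erfc(\sqrt2\,|\mathrm{Im}\,z|)^{\frac12},\qquad Z_n=\prod_{j=1}^n2^{\frac j2}\,\Gamma(j/2).
\]
The asymptotics of $\erfc$ and Stirling's formula give, for fixed $m$,
\begin{equation}\label{wsize}
w(z)\asymp \frac{e^{-|z|^2/2}}{(1+|\mathrm{Im}\,z|)^{\frac12}},\qquad \frac{Z_{n+m}}{Z_n}\asymp\beta_n(m):=(n!)^{\frac m2}n^{\frac{m(m-2)}4}.
\end{equation}
In the sector with $l$ eigenvalues in the upper half plane, the unordered eigenvalues of $\sqrt NG$ have density $2^lZ_N^{-1}|\Delta|\prod w$, with the product over all $N$ eigenvalues \cite{LS91,E97}. Hence, if $\zeta$ has $m$ points of which $l$ lie in the upper half plane, and $n=N-m$,
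\begin{equation}\label{palm}
\rho_N(\zeta)=2^l\,\frac{Z_n}{Z_N}\,|\Delta(\zeta)|\;\E\prod_{a=1}^m|w(\zeta_a)P_n(\zeta_a)|.
\end{equation}
Without the absolute values this average is a Pfaffian. For even $m$ and any $\zeta\in\C^m$,
\begin{equation}\label{pf}
\frac{Z_n}{Z_N}\,\Delta(\zeta)\;\E\prod_{a=1}^mw(\zeta_a)P_n(\zeta_a)=\Pf\{K_N(\zeta_a,\zeta_b)\}_{a,b=1}^m,
\end{equation}
where
\[
K_N(z,z')=\frac{z'-z}{2\sqrt{2\pi}}\,w(z)w(z')\sum_{j=0}^{N-2}\frac{(zz')^j}{j!}.
\]
For even $n$ this is \cite[Theorem 1.4]{SS23}, together with $Z_{n+2}/Z_n=2\sqrt{2\pi}\,n!$. The odd case follows from the even one. To see this, cancel the weights, multiply by $Z_N/Z_n$ and divide by $\prod_a\zeta_a^n$. On the left, each Laurent coefficient in $\zeta$ is a polynomial in $n$, as one sees by expanding $P_n$ in principal minors. On the right, summing from $j=N-2$ downwards shows that each coefficient is a rational function of $n$ with no poles on $n\geq0$. Two such functions that agree for all even $n$ are equal.

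We write $K_\infty$ for the kernel in which the sum is replaced by $e^{zz'}$.

\begin{lemma}\label{le:kernel}
For all $z,z'$ we have $|K_N(z,z')|\leq C$ and $|K_\infty(z,z')|\leq Ce^{-|z-\bar z'|^2/4}$. If $|z|,|z'|\leq R\sqrt N$, then
\[
K_N(z,z')=\begin{cases}K_\infty(z,z')+O(e^{-c\log^2N}),&|z|\leq\sqrt N-\log N,\\ O(e^{-c\log^2N}),&|z|\geq\sqrt N+\log N.\end{cases}
\]
\end{lemma}

\begin{proof}
Since $|z-z'|\leq|z-\bar z'|+2\min(|\mathrm{Im}\,z|,|\mathrm{Im}\,z'|)$, \eqref{wsize} gives
\[
|z-z'|\,w(z)w(z')\leq C(1+|z-\bar z'|)\,e^{-(|z|^2+|z'|^2)/2}.
\]
This proves the bound on $K_\infty$. Write $zz'=se^{i\theta}$ with $s\geq0$, and $x=\big||z|-|z'|\big|$, so that $|z-\bar z'|\leq x+\sqrt s\,|1-e^{i\theta}|$. The sequence $s^j/j!$ is unimodal, with sum $e^s$ and maximum at most $Ce^s/\sqrt{1+s}$. Summation by parts bounds $|1-e^{i\theta}|$ times the modulus of the truncated series by twice this maximum. Thus $|K_N|\leq C(1+x)e^{-x^2/2}\leq C$.

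Finally, for any set $J$ of indices, the Cauchy--Schwarz inequality gives
\[
e^{-(|z|^2+|z'|^2)/2}\sum_{j\in J}\frac{s^j}{j!}\leq\PP(\mathrm{Poisson}(|z|^2)\in J)^{\frac12}.
\]
The last two claims follow from Chernoff's bound, with $J=\{j>N-2\}$ and $J=\{j\leq N-2\}$ respectively.
\end{proof}

\begin{lemma}\label{le:moment}
Let $l$ be fixed, let $z_1,\ldots,z_l$ be arbitrary points of $|z|\leq R\sqrt n$, and put $\zeta=(z_1,\bar z_1,\ldots,z_l,\bar z_l)$. Then
\begin{equation}\label{moment}
\E\prod_{j=1}^l|w(z_j)P_n(z_j)|^2\leq C\beta_n(2l)\prod_{a<b}(1+|\zeta_a-\zeta_b|)^{-1}.
\end{equation}
If some $|z_j|\geq\sqrt n+2\log n$, the right-hand side may be multiplied by $e^{-c\log^2n}$.
\end{lemma}

\begin{proof}
By \eqref{pf} and Lemma \ref{le:kernel}, the bound holds with $|\zeta_a-\zeta_b|$ in place of $1+|\zeta_a-\zeta_b|$. The function $\log\E\prod_j|P_n(z_j)|^2$ is subharmonic in each variable, so it is at most its mean over the product of the unit circles centred at the $z_j$. Under this averaging $\log w(z_j)$ changes by $O(1)$, by \eqref{wsize}, and the mean of $\log|\zeta_a-\zeta_b|$ is at least $\log(1+|\zeta_a-\zeta_b|)-C$. This proves \eqref{moment}. In the last case the Pfaffian is $O(e^{-c\log^2n})$ on the whole product of circles.
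\end{proof}

\subsection{Proof of Theorem \ref{th:cluster}}
For (i) we assign random multiplicities $m_a$ to the points. Non-real points receive $1$. Each pair of real points receives $(2,0)$ or $(0,2)$, and each unpaired real point receives $2$ or $0$, by independent fair choices. Let $\mathbf E$ denote the average over these choices. Since $\mathbf Em_a=1$, H\"older's inequality and Lemma \ref{le:moment} give
\begin{align*}
\log\E\prod_a|wP_n(\zeta_a)|&\leq\mathbf E\log\E\prod_a|wP_n(\zeta_a)|^{m_a}\\
&\leq C+\mathbf E\log\beta_n\Big(\sum_am_a\Big)-\sum_{a<a'}\mathbf E(m_am_{a'})\log(1+|\zeta_a-\zeta_{a'}|).
\end{align*}
The sum $\sum_am_a$ has mean $m$ and variance $b$, so the second term equals $\log\beta_n(m)+\frac b4\log n$. Also $\mathbf E(m_am_{a'})=1$ unless the two points are paired, in which case the logarithm is bounded. Inserting this into \eqref{palm} proves the first claim. The second follows in the same way from the last part of Lemma \ref{le:moment}.

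For (ii) we first remove the absolute values in \eqref{palm}. The entire function $\hat P(z)=e^{-z^2/2}P_n(z)$ has modulus comparable to $|wP_n|$ in the strip $|\mathrm{Im}\,z|\leq2$. For a real doublet $\{x,y\}$ put $T=\hat P(x)\hat P(y)$, and let $J$ be the mean of $|\hat P|^2$ on the circle $|z-x|=2$. Cauchy's estimates give
\[
|T|\leq CJ,\qquad 0\leq|T|-T\leq\tfrac12\big(\hat P(x)-\hat P(y)\big)^2\leq Cr_N^2J.
\]
So the products of $|T|$ and of $T$ over the real doublets differ by at most $Cr_N^2\prod J$. The non-real points contribute a non-negative factor. By Lemma \ref{le:moment} and \eqref{pf},
\begin{equation}
\rho_N(\zeta)=2^l\,\big|\Pf\{K_N(\zeta_a,\zeta_b)\}\big|+O(r_N^2\Delta_*(\zeta)).
\end{equation}
As $\Delta_*(\zeta)\asymp\prod_j\varrho(\zeta^{(j)})$, this error is allowed in \eqref{factor}.

By Lemma \ref{le:kernel} the entries of the Pfaffian are bounded, and those linking different doublets are $O(e^{-c\log^2N})$. Up to an error of this size, the Pfaffian therefore factorises over the doublets and $K_N$ may be replaced by $K_\infty$. For the first two kinds of doublet the factors are
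\[
|K_\infty(x,x+h)|=\frac{he^{-h^2/2}}{2\sqrt{2\pi}},\qquad 2|K_\infty(z,\bar z)|=\frac{he^{h^2/2}}{\sqrt{2\pi}}\erfc(h/\sqrt2).
\]
For the third kind, let $y,y'\geq\log N$ be the imaginary parts of the two upper points $z,z'$. The entry $K_\infty(z,z')$ is $O(e^{-c\log^2N})$, and $|z-\bar z'|^2=4yy'+h^2$. The other two terms of the $4\times4$ Pfaffian give the factor
\[
\frac{1}{2\pi}\,e^{2y^2+2y'^2}\erfc(\sqrt2y)\erfc(\sqrt2y')\,\big|4yy'-(4yy'+h^2)e^{-h^2}\big|=\frac{h^2}{\pi^2}(1+o(1)).
\]
In each case we have obtained $(1+o(1))\varrho$. \qed

\subsection{Factorial moments of close pairs}
Given a configuration in $|z|\leq R\sqrt N$, join any two points at distance at most $r_N$. We call the configuration \emph{tight} if no point is isolated. If $z$ and $z'$ lie in opposite closed half planes then $|z-\bar z'|\leq|z-z'|$. So each connected component is either invariant under conjugation or contained in an open half plane.

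\begin{lemma}\label{le:tight}
The expected number of tight configurations of a given size in the spectrum of $\sqrt NG$ is $O(1)$. Those having a component with more than two points contribute $O(N^{-\frac12})$.
\end{lemma}

\begin{proof}
We integrate the bound of Theorem \ref{th:cluster}(i), pairing real points within components. An invariant component with $m$ points has $m$ real parameters, and it leaves one real point unpaired if $m$ is odd and none otherwise. Such a component contributes at most the first of the factors
\[
CN^{\frac14\mathbf 1_{m\ \mathrm{odd}}}\,\sqrt N\,r_N^{m-1}\,r_N^{\frac{m(m-1)}2},\qquad CN\,r_N^{2(m-1)}\,r_N^{m(m-1)}.
\]
A component with $m$ points in the upper half plane, together with its mirror image, contributes at most the second. Both are $O(1)$ for $m=2$ and $O(N^{-\frac12})$ for $m\geq3$.
\end{proof}

\begin{proposition}\label{pr:gauss}
Theorem \ref{th:poisson} holds for $X=G$.
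\end{proposition}

\begin{proof}
Fix a compact subset of $\C^2$ and take $R$ large. Any collection of pairs with atoms in this set, multiplied by $\sqrt N$ and completed by conjugation, forms a tight configuration. By Lemma \ref{le:tight} the number of such atoms has bounded moments of every order. It is thus enough to prove convergence in distribution.

Let $\Xi_N^\R$ consist of the atoms coming from real pairs and conjugate pairs, and let $\Xi_N^\C$ consist of those coming from pairs in the upper half plane. Apart from the mirror images of the latter, any other close pair generates a component with more than two points. Hence $\Xi_N=\Xi_N^\R+\Xi_N^\C+\overline{\Xi_N^\C}$ on our compact set with probability $1-O(N^{-\frac12})$.

For the same reason, a joint factorial moment of order $j$ of $(\Xi_N^\R,\Xi_N^\C)$ equals, up to $O(N^{-\frac12})$, an integral of $\rho_N$ over $j$ disjoint doublets. Consider the part of the domain where the hypotheses of Theorem \ref{th:cluster}(ii) fail. Either some point lies beyond $\sqrt N+3\log N$, or the centre of one doublet is confined, given the others, to a set of relative measure $O(N^{-\frac12}\log N)$. By Theorem \ref{th:cluster}(i) this part contributes $o(1)$. On the remaining part we use \eqref{factor}.

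For the first two kinds of doublet, the centre is $\sqrt N\mu$ and $\omega=\pm\sqrt Nh^2$. Lebesgue measure is $\sqrt N\,d\mu\,dh$ for the first kind and half of this for the second. In both cases $\varrho$ times Lebesgue measure equals $\frac1{4\sqrt{2\pi}}d\mu\,d\omega$. For the third kind let $v=z-z'$, taken up to sign. Then $\omega=\sqrt Nv^2$ and
\[
\frac{|v|^2}{\pi^2}\,N\,d^2\mu\,d^2v=\frac1{4\pi^2}\,d^2\mu\,d^2\omega.
\]
So the joint factorial moment measures converge to those of $(\mathcal P_\R,\mathcal P_\C)$, which implies convergence in distribution.
\end{proof}

\section{Smoothing by finitely many rows}\label{se:smooth}
Our aim here is a bound on expected derivatives of $F=F_f$, where $f$ is admissible. Take $X$ and $G$ independent and put
\[
X_t=tX+\sqrt{1-t^2}\,G,\qquad \tau=N^{-A_0},\qquad t_*=\sqrt{1-\tau^2},
\]
where $A_0$ is an arbitrary fixed constant. The entries of $\sqrt NX_t$ are copies of $\xi_t=t\xi+\sqrt{1-t^2}\,g$, with $g$ standard Gaussian. We write $x_e$ for the matrix entry in position $e=(i,j)$. For a finite multiset $\Gamma$ of positions let $\partial^\Gamma=\prod_{e\in\Gamma}\partial/\partial x_e$. The function $F$ is bounded by $CN^k$ but need not be smooth. However, for $t<1$ the matrix $X_t$ has a Schwartz density, and $\E\,\partial^\Gamma F(X_t)$ will mean the pairing of this density with the distribution $\partial^\Gamma F$. We write $\E_s$ for the expectation in which a bounded number of the variables $\xi_e$ are frozen at real values $s_e$, the matrix $G$ remaining random.

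Gaussian integration by parts gives $\E_s\partial^\Gamma F(X_t)=\E_s[F(X_t)H_\Gamma]$, where $H_\Gamma$ is $(N/(1-t^2))^{|\Gamma|/2}$ times a product of Hermite polynomials in the variables $\sqrt NG_e$, $e\in\Gamma$. Hence, for $t\leq t_*$ and all $s$,
\begin{equation}\label{trivial}
|\E_s\partial^\Gamma F(X_t)|\leq CN^k(\sqrt N/\tau)^{|\Gamma|}.
\end{equation}
The point of the next result is that its exponent depends neither on $\Gamma$ nor on $A_0$.

\begin{proposition}\label{pr:apriori}
For $\Gamma$ of fixed size, uniformly in $0\leq t\leq t_*$ and $\max_e|s_e|\leq\log N$, we have $\E_s\partial^\Gamma F(X_t)=O(N^{3k+1})$.
\end{proposition}

\subsection{Preliminaries}
In the rest of this section we write $X$ for $X_t$, and all estimates are uniform in $t$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $U\prec U'$ if $U\leq N^\epsilon U'$ with overwhelming probability for every $\epsilon>0$. We use four known results, valid for $0\leq t\leq1$.
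\begin{itemize}
\item[(F1)] $\PP(\|X\|>C+y)\leq2e^{-cN(1+y^2)}$ for $y\geq0$ \cite[Theorem 4.4.5]{V18}.
\item[(F2)] For all $R,D$ there is $B_0$ such that $\PP(\|(X-z)^{-1}\|>N^{B_0})\leq CN^{-D}$ for each $|z|\leq R$ \cite[Theorem 2.1]{TV08}. That theorem allows any deterministic shift of polynomial norm, so uniformity in $t$ follows by conditioning on the summand of $X_t$ with the smaller coefficient.
\item[(F3)] If $\boldsymbol\xi$ is a vector of independent copies of $\xi_t$, then for any real matrix $M\neq0$ and vector $y$ we have $\PP(|M\boldsymbol\xi-y|<\frac12\|M\|_\HS)\leq2\exp(-c\|M\|_\HS^2/\|M\|^2)$ \cite[Corollary 2.4]{RV13}. Stacking real and imaginary parts extends this to complex $M$ and $y$.
\item[(F4)] For each $\epsilon>0$, with overwhelming probability every disc, of any radius $y$, contains at most $CNy^2+N^\epsilon$ eigenvalues. This follows from the local circular law \cite[Theorem 1.2]{Y14} and (F1) by covering with discs of radius $N^{-\frac12+\frac\epsilon4}$.
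\end{itemize}

Let $L(z)=\log|\det(z-X)|$, so that $\frac1{2\pi}$ times the Laplacian of $L$ is the counting measure of the eigenvalues. By inclusion--exclusion over coinciding indices, $F$ is a sum of boundedly many integrals
\begin{equation}\label{girko}
\int_{\C^{k'}}\psi(z)\prod_{a=1}^{k'}L(z_a)\,dz,\qquad 1\leq k'\leq k,
\end{equation}
where $\psi$ is smooth, is supported in $\{\max_a|z_a|\leq R\}$ for some fixed $R$, and satisfies $|\psi|\leq CN^{2k}$. We also have the deterministic bound
\begin{equation}\label{L2}
\|L\|_{L^2(|z|\leq R)}\leq CN\log(2+\|X\|).
\end{equation}

\subsection{Sums of kernels}
Fix $\nu$, $R$ and $A_1$. Let $\{z_1,\ldots,z_\nu\}$ be invariant under conjugation, with
\begin{equation}\label{sep}
|z_a|\leq R,\qquad |z_a-z_b|\geq N^{-A_1}\quad(a\neq b).
\end{equation}
The next three lemmas are uniform over such sets and over $t<1$. For $I\subset\{1,\ldots,N\}$ let $\C^I$ denote the vectors supported on $I$, and define
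\[
V_{I,a}=\{v\in\C^N:(X-z_a)v\in\C^I\},\qquad V_I=\sum_{a=1}^\nu V_{I,a}.
\]
These spaces depend only on the rows outside $I$. Let $X'=X_{I^cI^c}$ and $W=X_{I^cI}$. Almost surely $X'-z_a$ is invertible, and then $V_{I,a}$ is the image of the injective map
\begin{equation}\label{iota}
\iota_a:\C^I\to\C^N,\qquad \iota_ay=\big(y,\,-(X'-z_a)^{-1}Wy\big).
\end{equation}

\begin{lemma}\label{le:Z}
There is $\gamma\in(0,1)$ such that the following hold with overwhelming probability, for all $I$ with $|I|\leq N^{\frac14}$.

\textup{(a)} The sum defining $V_I$ is direct, and the operator $\cZ$ on $V_I$ that acts as $z_a$ on $V_{I,a}$ satisfies $\|\cZ\|\leq C$.

\textup{(b)} Every $v\in V_I$ is at distance at least $\gamma|v|$ from all vectors with at most $N^{\frac14}$ non-zero coordinates.
\end{lemma}

\begin{proof}
We work on the event $\|X\|\leq C$ and the event of Lemma \ref{le:krylov}. Let $p(x)=\prod_a(x-z_a)$. Let $v=\sum_av_a$ with $y_a=(X-z_a)v_a\in\C^I$. Then
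\[
p(X)v=\sum_a\prod_{b\neq a}(X-z_b)\,y_a=\sum_{j<\nu}X^jb_j,\qquad b_j\in\C^I,\qquad b_{\nu-1}=Xv-\sum_az_av_a.
\]
Lemma \ref{le:krylov} gives $|b_{\nu-1}|\leq2|p(X)v|$, so $|\sum_az_av_a|\leq C|v|$. If $v=0$, iteration gives $\sum_az_a^jv_a=0$ for all $j$, and hence every $v_a=0$. This proves (a).

If $y$ is supported on a set $J$ with $|J|\leq N^{\frac14}$, then $p(X)(y-v)=X^\nu y+\sum_{j<\nu}X^jb_j'$ with $b_j'\in\C^{I\cup J}$. Lemma \ref{le:krylov} gives $|y|\leq C|y-v|$, and so $|v|\leq(C+1)|y-v|$.
\end{proof}

The next lemma will be needed for the points $z_a$ close to the origin. Its proof is in the spirit of the geometric delocalisation arguments of \cite{RV15,NV18}.

\begin{lemma}\label{le:deloc}
Fix an integer $n\geq0$, and let $|I|$ be at most a fixed power of $\log N$. Then, simultaneously for all $v\in V_I$,
\begin{equation}\label{deloc}
|v_I|\prec N^{-\frac12}|v|+|\cZ^nv|.
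\end{equation}
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. Assume the lemma for $n$, for all values of the other fixed parameters. Put $r=|I|$ and $m=\lceil r\log^2N\rceil$. For a matrix $\Psi$, let $\|\Psi\|_{(m)}$ be its Hilbert--Schmidt distance from the matrices of rank at most $m$. Left multiplication by a suitable contraction lowers the $m$ largest singular values of $\Psi$ to the $m$-th one and leaves the others unchanged. Applying (F3) to the resulting matrix gives
\begin{equation}\label{smallball}
\sup_y\PP\big(|\Psi\boldsymbol\xi-y|<\tfrac12\|\Psi\|_{(m)}\big)\leq2e^{-cm}.
\end{equation}
Write $v=\sum_a\iota_au_a$ with $u=(u_{a,i})\in\C^{\nu r}$, and let $W_i$, $i\in I$, be the columns of $W$. By \eqref{iota},
\[
(\cZ^lv)_{I^c}=-\sum_{i\in I}\Psi_i^{(l)}W_i,\qquad \Psi_i^{(l)}=\sum_az_a^l\,u_{a,i}\,(X'-z_a)^{-1}.
\]
We claim that with overwhelming probability, for all $u$, all $i\in I$ and $l\in\{0,n+1\}$,
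\begin{equation}\label{Psibound}
N^{-\frac12}\|\Psi_i^{(l)}\|_{(m)}\leq2|\cZ^lv|+N^{-1}|v|.
\end{equation}
Given $D$, (F2) lets us assume $\|(X'-z_a)^{-1}\|\leq N^{B_0}$ at the cost of probability $O(N^{-D})$. Condition on $X'$ and the columns other than $W_i$, and apply \eqref{smallball}. We can take a union bound over $u$ in an $N^{-B_1}$-net of the unit sphere, since this has $e^{O(r\log N)}$ points. On the event $\|X\|\leq C$, both $\|\Psi_i^{(l)}\|_{(m)}$ and $\cZ^lv$ are $N^{B_0+1}$-Lipschitz in $u$. This gives \eqref{Psibound} with the last term replaced by $3N^{B_0+1-B_1}|u|$. Since $\iota_au_a=\prod_{b\neq a}\frac{\cZ-z_b}{z_a-z_b}\,v$, Lemma \ref{le:Z} and \eqref{sep} give $|u|\leq CN^{\nu A_1}|v|$. Taking $B_1$ large proves the claim.

Choose at least $N/(4m)$ disjoint deterministic blocks $J\subset I^c$ of size $2m+1$. Let $V_J'$ and $\cZ'$ be the spaces and operators built from $X'^{\mathrm T}$. Rescaling by $\sqrt{N/(N-r)}$, we may apply Lemma \ref{le:Z} and the inductive hypothesis to this matrix, for all the blocks at once. Moreover the rows of $X'^{\mathrm T}$ indexed by $J$ are independent of $V'_J$, whose dimension is at most $\nu|J|$. Their inner products with an orthonormal basis of $V'_J$ are subgaussian, so
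\begin{equation}\label{indep}
|(X'^{\mathrm T}v')_J|\prec N^{-\frac12}|v'|\qquad\text{for all }v'\in V_J'.
\end{equation}

Now fix $v$ and $i\in I$. For $l\in\{0,n+1\}$ write $\Psi_i^{(l)}=M_l+E_l$, with $M_l$ of rank at most $m$ and $\|E_l\|_\HS=\|\Psi_i^{(l)}\|_{(m)}$. By averaging, there is a block $J$ whose rows carry at most a fraction $8m/N$ of $\|E_l\|_\HS^2$ for both values of $l$. As $|J|>2m$, there is a unit vector $y\in\C^J$ with $M_l^{\mathrm T}y=0$ for both values. The vector
\[
v'=\sum_au_{a,i}(X'^{\mathrm T}-z_a)^{-1}y
\]
lies in $V_J'$, and $\cZ'^lv'=(\Psi_i^{(l)})^{\mathrm T}y=E_l^{\mathrm T}y$. Hence \eqref{Psibound} gives
\[
|v'|\prec|v|,\qquad|\cZ'^{n+1}v'|\prec|\cZ^{n+1}v|+N^{-1}|v|.
\]
On the other hand $X'^{\mathrm T}v'-\cZ'v'=\sum_au_{a,i}\,y=v_i\,y$. Restrict this identity to $J$, use \eqref{indep}, and apply the inductive hypothesis to $\cZ'v'$. We obtain
\[
|v_i|\prec N^{-\frac12}|v'|+|\cZ'^{n+1}v'|\prec N^{-\frac12}|v|+|\cZ^{n+1}v|.
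\]
Summing over $i\in I$ completes the induction.
\end{proof}

From now on $r=|I|$ is bounded. Both $V_I$ and $\cZ$ are invariant under conjugation. On the event of Lemma \ref{le:Z}, the real space $V=V_I\cap\R^N$ therefore has dimension $d=\nu r$ and is preserved by $\cZ$. Following \cite{RV09}, define for a subspace $U\subset\R^N$
\[
\LCD(U)=\inf\big\{|\theta|:\theta\in U,\ \dist(\theta,\mathbb Z^N)<\min(\gamma|\theta|,\log N)\big\}.
\]
Let $\varphi$ be the characteristic function of $\xi_t$, and let $\tilde\xi$ be the difference of two independent copies of $\xi_t$. Then $\PP(\frac12\leq|\tilde\xi|\leq C)\geq c$, and $|\varphi(x)|^2=\E\cos(x\tilde\xi)\leq\exp(-c\,\E\dist(x\tilde\xi/2\pi,\mathbb Z)^2)$. Consequently
\begin{equation}\label{charfn}
\prod_{j=1}^N|\varphi(\theta_j)|\leq Ce^{-c\min(|\theta|^2,\,\log^2N)},\qquad\theta\in U,\quad|\theta|\leq c\LCD(U).
\end{equation}
This remains true if a bounded number of factors are omitted, since each coordinate contributes at most $\frac14$ to the squared distance.

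\begin{lemma}\label{le:lcd}
For every fixed $A_2$, we have $\LCD(V)\geq N^{A_2}$ with overwhelming probability.
\end{lemma}

\begin{proof}
We work on the event of Lemma \ref{le:Z}, with $\|X\|\leq C$. An integer vector of norm at most $2N^{\frac19}$ has at most $N^{\frac14}$ non-zero coordinates for large $N$, so part (b) gives $\LCD(V)\geq N^{\frac19}$. It remains to exclude $\ell\leq\LCD(V)<2\ell$ for $O(\log N)$ values of $\ell\in[N^{\frac19},N^{A_2}]$.

Put $\alpha=(\log N)/\ell$. Let $\mathcal Q$ be the set of $N\times d$ matrices with orthonormal columns whose span has $\LCD\geq\ell$, and whose first column is $\theta/|\theta|$ for some $\theta$ with $\ell\leq|\theta|\leq2\ell$ and $\dist(\theta,\mathbb Z^N)\leq\log N$. This first column is within $2\alpha$ of the direction of an integer vector of norm at most $3\ell$. Hence $\mathcal Q$ contains a $C\alpha$-net with at most
\[
(C+C\ell/\sqrt N)^N(C/\alpha)^{(d-1)N}
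\]
elements. For $Q\in\mathcal Q$ and $x\geq\alpha$, Esseen's inequality and \eqref{charfn} give
\[
\sup_y\PP(|Q^{\mathrm T}\boldsymbol\xi-y|\leq x)\leq Cx^d\int_{|\theta|\leq1/x}\big|\E e^{i\langle Q\theta,\boldsymbol\xi\rangle}\big|\,d\theta\leq Cx^d.
\]
Thus $\E\exp(-|Q^{\mathrm T}\boldsymbol\xi-y|^2/\alpha^2)\leq C\alpha^d$. By independence of the rows and Markov's inequality, for any fixed $d\times d$ matrix $M$,
\begin{equation}\label{tensor}
\PP\big(\|(XQ-QM)_{I^c}\|_\HS\leq C\alpha\big)\leq(C'\alpha)^{d(N-r)},
\end{equation}
where the subscript selects the rows outside $I$.

Every $v\in V$ satisfies $(Xv)_{I^c}=(\cZ v)_{I^c}$. So if $\ell\leq\LCD(V)<2\ell$, there are $Q\in\mathcal Q$ and $M$ with $\|M\|\leq C$ such that $(XQ-QM)_{I^c}=0$. The event in \eqref{tensor} then occurs for some $Q$ in our net and some $M$ in an $\alpha$-net of size $(C/\alpha)^{d^2}$. Its total probability is at most $N^C(C\alpha+CN^{-\frac12}\log N)^N$, which is at most $e^{-N}$ for large $N$.
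\end{proof}

\subsection{Proof of Proposition \ref{pr:apriori}}
It suffices to treat one integral \eqref{girko}. Choose a non-empty set $I$ of bounded size $r$ such that $I\times I$ contains $\Gamma$ and the frozen positions. Adjoin to $z_1,\ldots,z_{k'}$ their conjugates, so that $\nu=2k'$. Fix a small $\epsilon>0$, an integer $n\geq1/\epsilon$ and a large $D$.

Call $z$ and the rows outside $I$ \emph{good} if all of the following hold:
\begin{itemize}
\item the separation \eqref{sep}, with $A_1=D$;
\item the bounds $\|X'\|+\|W\|\leq C$ and $\|(X'-z_a)^{-1}\|\leq N^{B_0}$;
\item Lemma \ref{le:Z}(a) for this $I$, and \eqref{deloc} with the factor $N^\epsilon$;
\item the bound $\LCD(V)\geq N^2/\tau$.
\end{itemize}
For suitable $B_0$, the complement has measure $O(N^{-D})$ under $dz\,d\PP$. By the representation with $H_\Gamma$, \eqref{L2} and Cauchy--Schwarz, it contributes $O(N^{C-D/2})$, where the exponent $C$ does not depend on $D$. We choose $D$ so that this is $O(1)$.

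Now fix good data. For a real matrix $B$ supported on $I\times I$ let
\[
h(B)=\E_s\Big[\prod_{a=1}^{k'}\log|\det(X+B-z_a)|\ \Big|\ \text{rows outside }I\Big].
\]
We must show that $\partial^\Gamma h(0)=O(N^{k+1})$.

\smallskip
\emph{Reduction to bounded dimension.} Let $Y:V\to\R^I$ be the map $v\mapsto\sqrt N(Xv)_I$, extended linearly to $V_I$. Using an orthonormal basis of $V$ we regard $Y$ as a point of $\R^{rd}$. The Schur complement formula gives
\[
\det(X+B-z_a)=\det(X'-z_a)\det(S_a(Y)+B),\qquad S_a(Y)=N^{-\frac12}Y\iota_a-z_a.
\]
The rows of $Y$ are independent. The characteristic function of each is bounded by \eqref{charfn} for $|\theta|\leq N/\tau$, and by $e^{-\tau^2|\theta|^2/2}$ everywhere. By Fourier inversion, every derivative of the density $\pi$ of $Y$ is bounded uniformly in $N$. Also $Y$ has uniformly subgaussian tails about its mean $Y_0$, and $|Y_0|\leq C\log N$. Interpolating on unit cubes between the $L^1$ norm and a higher derivative (the Gagliardo--Nirenberg inequality) yields
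\begin{equation}\label{schwartz}
|\nabla^j\pi(Y)|\leq C_je^{-c_j|Y-Y_0|^2},\qquad j\geq0.
\end{equation}

\smallskip
\emph{Absorbing the shift.} Choose $\delta\in\{2^{-j}N^{-\epsilon}:0\leq j\leq\nu\}$ such that no $|z_a|$ lies in $(\delta/2,\delta]$. Let $P$ be the spectral projection of $\cZ$ for the points with $|z_a|\leq\delta/2$. Let $\Lambda$ act on $V_{I,a}$ as $0$ for these points and as $z_a^{-1}$ for the others. Both operators preserve $V$. Since $\prod_a(\cZ-z_a)=0$ and $\|\cZ\|\leq C$, we have $\|(x-\cZ)^{-1}\|\leq C\delta^{-\nu}$ on the circle $|x|=3\delta/4$. Integrating against $1$, $x^{-1}$ and $x^n$ around this circle gives
\[
\|P\|+\|\Lambda\|\leq C\delta^{-\nu},\qquad\|\cZ^nP\|\leq C\delta^{n-\nu}.
\]
Define $E:V\to\R^I$ by $Ev=\sqrt N(Pv)_I$. As $\delta^n\leq N^{-1}$, \eqref{deloc} shows that
\begin{equation}\label{cost}
\|\Lambda\|+\|E\|\leq CN^{(\nu+1)\epsilon}.
\end{equation}
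Consider the affine map $T_BY=Y-B(Y\Lambda+E)$ of $\R^{rd}$, which is invertible for small $B$. Since $(\iota_ay)_I=y$, we have the exact identity
\begin{equation}\label{absorb}
S_a(T_BY)+B=\begin{cases}S_a(Y),&|z_a|\leq\delta/2,\\(1-B/z_a)\,S_a(Y),&|z_a|>\delta.\end{cases}
\end{equation}
Put $L_a(Y)=\log|\det(X'-z_a)|+\log|\det S_a(Y)|$, and let $\mathcal J(B)$ be the Jacobian of $T_B$. Changing variables,
\begin{equation}\label{hB}
h(B)=\mathcal J(B)\int\prod_{a=1}^{k'}\Big(L_a(Y)+\mathbf 1_{|z_a|>\delta}\log|\det(1-B/z_a)|\Big)\,\pi(T_BY)\,dY.
\end{equation}
The singular functions $L_a$ no longer depend on $B$. Differentiating, and using \eqref{schwartz} and \eqref{cost},
\[
|\partial^\Gamma h(0)|\leq CN^{(\nu+1)\epsilon|\Gamma|}\int\prod_{a=1}^{k'}(1+|L_a(Y)|)\,(1+|Y|)^{|\Gamma|}e^{-c|Y-Y_0|^2}\,dY.
\]

It remains to bound the logarithms. The first term of $L_a$ is $O(N\log N)$. The polynomial $\det S_a(Y)$ has degree at most $r$ and coefficients $O(N^C)$. Its constant term has modulus $|z_a|^r\geq N^{-C}$, because $|z_a-\bar z_a|\geq N^{-D}$. Its $L^2$ norm with respect to the Gaussian weight above therefore lies between $N^{-C}$ and $N^C$. For a polynomial $q$ of degree at most $r$, the Gaussian measure of $\{|q|\leq y\|q\|_2\}$ is $O(y^{1/r})$ \cite{CW01}. So $\log|\det S_a|$ is $O(\log N)$ in every $L^p$, $p<\infty$. Altogether $\partial^\Gamma h(0)=O(N^{k+(\nu+1)\epsilon|\Gamma|}\log^CN)$, and it suffices to take $\epsilon$ small. \qed

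\section{Comparison with the Gaussian ensemble}\label{se:compare}
We now prove Theorem \ref{th:compare} by repeatedly improving the exponent in Proposition \ref{pr:apriori}. Write $\langle\cdot\rangle$ for the expectation under $X_t$, and $a(\Gamma)=\langle\partial^\Gamma F_f\rangle$. We regard $\Gamma$ as a directed multigraph, with an edge from $i$ to $j$ for each position $(i,j)$. The degree of a vertex is the number of edge ends at it. By permutation invariance, $a(\Gamma)$ depends only on the isomorphism class of $\Gamma$. For $\alpha\geq0$ consider the statement
\begin{equation}\tag{$\mathbf H_\alpha$}
\sup_{0\leq t\leq t_*}|a(\Gamma)|=O(N^\alpha\Theta)\quad\text{for every admissible $f$ and every fixed $\Gamma$.}
\end{equation}
Proposition \ref{pr:apriori} gives this with $\alpha=3k+1+A$. In the next three lemmas we assume $(\mathbf H_\alpha)$ and write $M=N^\alpha\Theta$. Mollification shows that the indicator of $S^{(u)}$ is dominated by an admissible function, so in particular $\langle\cN_u\rangle=O(M)$.

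\subsection{Cumulant expansions}
Let $\kappa_j$ denote the cumulants of $\xi$.

\begin{lemma}\label{le:cumulant}
For any position $e$, and any fixed number of distinct positions $e_1,\ldots,e_s$,
\begin{align}
N\langle x_e\partial^\Gamma F\rangle&=a(\Gamma+e)+\frac{t^3\kappa_3}{2\sqrt N}\,a(\Gamma+2e)+O(N^{-1}M),\label{c1}\\
N^s\langle x_{e_1}\cdots x_{e_s}\partial^\Gamma F\rangle&=a(\Gamma+e_1+\cdots+e_s)+O(N^{-\frac12}M),\label{c2}\\
\langle x_e^2\,\partial^\Gamma F\rangle&=O(N^{-1}M),\label{c3}\\
\frac{d}{dt}\langle F\rangle&=\sum_e\left(\frac{t^2\kappa_3}{2N^{\frac32}}\,a(3e)+\frac{t^3\kappa_4}{6N^2}\,a(4e)\right)+O(N^{-\frac12}M).\label{c4}
\end{align}
\end{lemma}

\begin{proof}
Let $Q$ be a polynomial in $\xi$ and $g$, and define $c_j$ by the formal series $\sum_jc_jy^j=\E[Qe^{y\xi_t}]/\E e^{y\xi_t}$. For $q\geq\deg Q$ and a function $\phi$ of one variable,
\begin{equation}\label{onevar}
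\E[Q\,\phi(\xi_t)]=\sum_{j=0}^qc_j\,\E\phi^{(j)}(\xi_t)+\int\E\phi^{(q+1)}\big(tx+\sqrt{1-t^2}\,g\big)\,\vartheta(dx),
\end{equation}
where the signed measure $\vartheta$ has uniformly bounded total variation and subgaussian tails. To verify this, put $\tilde\phi(y)=\E\phi(y+\sqrt{1-t^2}\,g)$ and remove the powers of $g$ from $Q$ by Gaussian integration by parts. Taylor's formula at $0$ then expresses the left-hand side, and each $\E\phi^{(j)}(\xi_t)$, in terms of $\tilde\phi(0),\ldots,\tilde\phi^{(q)}(0)$ and a remainder of the stated form. The latter relations are unitriangular and can be inverted. The coefficients are identified by taking $\phi$ to be a polynomial.

Apply \eqref{onevar} successively in the relevant entries. Every derivative brings a factor $N^{-\frac12}$. Each remainder is an average of expectations $\E_s$, with at least $q+1$ such factors. We bound it by Proposition \ref{pr:apriori} when the frozen values are at most $\log N$ in modulus, and by \eqref{trivial} and the tail of $\vartheta$ otherwise. The remainder is thus $O(N^{3k+1-(q+1)/2})$. As $M\geq N^{-A}$, this is negligible for large $q$, even after summation over $e$. The other terms are bounded by $(\mathbf H_\alpha)$.

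The choice $Q=\xi_t$ has $(c_0,c_1,c_2)=(0,1,t^3\kappa_3/2)$ and gives \eqref{c1} and \eqref{c2}. The choice $Q=\xi_t^2$ gives \eqref{c3}. For \eqref{c4}, use $\frac d{dt}\E\phi(\xi_t)=\E[\xi\phi'(\xi_t)]-t\,\E\phi''(\xi_t)$ and take $Q=\xi$, for which $c_j=t^j\kappa_{j+1}/j!$.
\end{proof}

\subsection{Consequences of invariance}
A \emph{splitting} of $\Gamma$ is a partition of the edge ends at each vertex into pairs. Given a splitting $\varsigma$, let $\Gamma_\varsigma$ be the graph obtained by making each pair a separate vertex. All its vertices have degree two. If $\Gamma$ has a vertex of odd degree, there are no splittings.

\begin{lemma}\label{le:wick}
We have $a(\Gamma)=\sum_\varsigma a(\Gamma_\varsigma)+O(N^{-1}M)$, where the sum is over all splittings.
\end{lemma}

\begin{proof}
Since $F$ is invariant under orthogonal conjugation, it is annihilated by
\[
\mathcal L_{jj'}=\sum_{l=1}^N\big(x_{jl}\partial_{j'l}-x_{j'l}\partial_{jl}+x_{lj}\partial_{lj'}-x_{lj'}\partial_{lj}\big),\qquad j\neq j'.
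\]
Hence $\langle[\partial^{\Gamma'},\mathcal L_{jj'}]F\rangle=-\langle\mathcal L_{jj'}\partial^{\Gamma'}F\rangle$ for any $\Gamma'$. Expand the right-hand side by \eqref{c1}. The leading terms cancel in pairs for each $l$. In the terms containing $\kappa_3$, the vertex $l$ has degree three, except for boundedly many values of $l$. Therefore
\begin{equation}\label{ward}
\langle[\partial^{\Gamma'},\mathcal L_{jj'}]F\rangle=N^{-\frac12}\sum_ib_i\,a(\Gamma_i)+O(N^{-1}M),
\end{equation}
where the sum has boundedly many terms, $b_i=O(1)$, and each $\Gamma_i$ has a vertex of degree three.

Fix $n>2|\Gamma|$ and label the vertices of $\Gamma$, and of each $\Gamma_\varsigma$, within $\{1,\ldots,n-1\}$. The group $\mathrm O(n)$ acts by conjugation on the space $\mathcal H$ of homogeneous polynomials of degree $|\Gamma|$ in $(\partial_{ij})_{i,j\leq n}$. Put
\[
p=\partial^\Gamma-\sum_\varsigma\partial^{\Gamma_\varsigma}\in\mathcal H.
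\]
An invariant linear functional on $\mathcal H$ lifts to $(\R^n)^{\otimes2|\Gamma|}$, with one tensor factor for each edge end. By the first fundamental theorem of invariant theory \cite{W39}, the lift is a combination of contractions along pairings of the edge ends. Such a contraction equals $1$ on $\Gamma$ if its pairing is a splitting, and $0$ otherwise. It equals $1$ on $\Gamma_\varsigma$ if its pairing is $\varsigma$, and $0$ otherwise. So every invariant functional vanishes on $p$, and the average of $p$ over $\mathrm O(n)$ is zero.

As $p$ is fixed by the reflection in the $n$-th coordinate, its average over $\mathrm{SO}(n)$ is also zero. For a compact connected group, the vectors of zero average are spanned by the images of the Lie algebra. Thus $p$ is a linear combination of commutators $[\partial^{\Gamma'},\mathcal L_{jj'}]$ with coefficients independent of $N$, and $\langle pF\rangle$ has the form of the right-hand side of \eqref{ward}. In particular $a(\Gamma)=O(N^{-\frac12}M)$ for every graph with a vertex of odd degree. Applying this to the graphs $\Gamma_i$ gives $\langle pF\rangle=O(N^{-1}M)$.
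\end{proof}

A \emph{double edge} is a graph $2e$ with $e$ off the diagonal. The \emph{rectangle} $\square$ is the graph $\{ij,ij',i'j,i'j'\}$ on four distinct vertices.

\begin{lemma}\label{le:small}
If one component of $\Gamma$ is a double edge, then $a(\Gamma)=O(N^{-\sigma}M)$. Moreover $a(\square)=O(N^{-\sigma+\epsilon}M)$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be $\Gamma$ with the double edge removed, and let $\mathcal E=\sum_ex_e\partial_e$ be the generator of dilations. By \eqref{c1},
\[
\langle\partial^{\Gamma'}\mathcal EF\rangle=|\Gamma'|\,a(\Gamma')+\sum_e\langle x_e\partial^{\Gamma'+e}F\rangle=Na(\Gamma)+O(N^{\frac12}M).
\]
But $\mathcal EF_f=\eta^{-1}F_{f'}$, where $f'(z)=\eta\frac d{dy}f(e^yz)|_{y=0}$ is admissible. So the left-hand side is $O(\eta^{-1}M)$, which proves the first claim.

For the second claim we introduce the operator
\begin{equation}
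\Omega=\sum_{i,j,i',j'}x_{ij}\,x_{i'j'}\,\partial_{ij'}\,\partial_{i'j}.
\end{equation}
By \eqref{c2} and \eqref{c3}, the terms with a repeated index contribute $O(NM)$ to $\langle\Omega F\rangle$, and
\begin{equation}\label{rect}
a(\square)=N^{-2}\langle\Omega F\rangle+O(N^{-\frac12}M).
\end{equation}
On functions of the spectrum, $\Omega$ acts as an operator of Calogero--Sutherland type, cf.\ \cite{OP83}. Indeed, at a matrix with simple spectrum and spectral projections $\Pi_p$, perturbation theory gives
\[
\partial_{ij'}\lambda_p=(\Pi_p)_{j'i},\qquad\partial_{ij'}\partial_{i'j}\lambda_p=\sum_{q\neq p}\frac{(\Pi_p)_{ji}(\Pi_q)_{j'i'}+(\Pi_q)_{ji}(\Pi_p)_{j'i'}}{\lambda_p-\lambda_q}.
\]
It follows that
\begin{equation}\label{radial}
\sum_{i,j,i',j'} x_{ij}x_{i'j'}\,\partial_{ij'}\lambda_p\,\partial_{i'j}\lambda_q=\delta_{pq}\lambda_p^2,\qquad\Omega\lambda_p=2\sum_{q\neq p}\frac{\lambda_p\lambda_q}{\lambda_p-\lambda_q}.
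\end{equation}
Regard $F$ as a smooth function of $(\lambda_1,\ldots,\lambda_N)\in\C^N$, with Wirtinger derivatives $D_p$ and $\bar D_p$, and define $\bar p$ by $\lambda_{\bar p}=\bar\lambda_p$. The chain rule gives
\begin{equation}\label{OmegaF}
\Omega F=\sum_p\lambda_p^2(D_p+\bar D_{\bar p})^2F+2\,\mathrm{Re}\sum_{p\neq q}\lambda_p\lambda_q\,\frac{D_pF-D_qF}{\lambda_p-\lambda_q}.
\end{equation}
By Lemma \ref{le:nosing} the distribution $\Omega F$ has no singular part, so we may compute $\langle\Omega F\rangle$ from this formula.

Suppose that $f$ is supported in $S^{(u)}$. The first sum is $O(\|X\|^2\eta^{-2}\cN_u)$. For the pairs with $|\lambda_p-\lambda_q|>\eta$ we use $\sum_p|D_pF|\leq C\eta^{-1}\cN_u$. For the other pairs, match each $k$-tuple containing $p$ with the tuple obtained by exchanging $p$ and $q$. Their contributions to $D_pF$ and $D_qF$ differ by at most $C\eta^{-2}|\lambda_p-\lambda_q|$, and both vanish unless the first tuple is counted by $\cN_{u+2}$. Altogether
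\[
|\Omega F|\leq C\|X\|^2\,\eta^{-1}\,\cN_{u+2}\,\sup_z\sum_q\frac1{\eta+|z-\lambda_q|}.
\]
By (F4) and a dyadic decomposition the supremum is $\prec N$, and it never exceeds $N^2$. Using also (F1), we find $\langle\Omega F\rangle=O(N^{1+\epsilon}\eta^{-1}M)$. The claim now follows from \eqref{rect}.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{th:compare}]
We first choose $A_0$. In each integral \eqref{girko}, outside a set of $dz\,d\PP$-measure $O(N^{-D})$ we have $\|X\|+\|G\|\leq C$ and $\|(X-z_a)^{-1}\|\leq N^{B_0}$ for all $a$, by (F1) and (F2). There $L(z_a)=O(N\log N)$ and $\|X-X_{t_*}\|\leq C\tau$. So for $A_0>B_0$, replacing $X$ by $X_{t_*}$ changes $L(z_a)$ by $O(N^{B_0+1}\tau)$. The exceptional set is handled by \eqref{L2} and Cauchy--Schwarz. Taking first $D$ and then $A_0$ large, we obtain
\begin{equation}\label{remove}
\E|F(X)-F(X_{t_*})|=O(N^{-A-1}).
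\end{equation}

Now assume $(\mathbf H_\alpha)$ and consider \eqref{c4}. The diagonal positions contribute $O(N^{-\frac12}M)$. For $e$ off the diagonal, $3e$ has no splittings, so $a(3e)=O(N^{-1}M)$ by Lemma \ref{le:wick}. Of the nine splittings of $4e$, three give two double edges and six give the rectangle. Lemmas \ref{le:wick} and \ref{le:small} therefore give $a(4e)=O(N^{-\sigma+\epsilon}M)$. Integrating in $t$,
\begin{equation}\label{step}
\sup_{t\leq t_*}|\E F(X_t)-\E F(G)|=O(N^{\alpha-\sigma+\epsilon}\Theta).
\end{equation}
Put $\alpha'=\max(\alpha-\sigma,0)$. Applying \eqref{step} to an admissible majorant of the indicator of $S^{(u)}$, and using the hypothesis on $G$, we get
\begin{equation}\label{count}
\langle\cN_u\rangle=O(N^{\alpha'+\epsilon}\Theta).
\end{equation}

We claim that $(\mathbf H_{\alpha'+2\epsilon})$ holds. By Lemma \ref{le:wick} it suffices to treat graphs $\Gamma$ in which every vertex has degree two. A repeated position in such a graph forms a component that is a double edge, and this case is covered by Lemma \ref{le:small}. Otherwise $\Gamma$ consists of $s$ distinct positions on $s$ vertices. Let $U_\Gamma$ be the average of $N^s\prod_{e\in\Gamma}x_e$ over all relabellings of the vertices. By \eqref{c2} and permutation invariance,
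\[
a(\Gamma)=\langle FU_\Gamma\rangle+O(N^{-\frac12}M).
\]
The polynomial $U_\Gamma$ is an average of order $N^s$ orthogonal monomials, each with second moment $N^s$, so $\langle U_\Gamma^2\rangle=O(1)$. It is multilinear of fixed degree, so all its moments are bounded by hypercontractivity \cite{MOO10}. Since $|F|\leq C\cN_u\leq CN^k$, we get $|\langle FU_\Gamma\rangle|\leq CN^\epsilon\langle\cN_u\rangle+O(N^{-A})$. The claim follows from \eqref{count}.

After finitely many iterations we obtain $(\mathbf H_\alpha)$ for any given $\alpha>0$. Then \eqref{remove} and \eqref{step} prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:gap} and \ref{th:poisson}]
Take $\sigma=\frac14$, so that $\eta=N^{-\frac34}$, and let $\phi\in C_c^\infty(\C^2)$ be real. Expanding $\Xi_N(\phi)^j$ according to coincidences among the indices writes it as a finite sum of statistics $F_f$ with $k\leq2j$. For large $R$, each $f$ is admissible with respect to
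\[
S=\Big\{z\in\C^k:\ |z_a|\leq R\ \text{ and }\ \min_{b\neq a}|z_a-z_b|\leq R\eta\ \text{ for every }a\Big\}.
\]
After a further increase of $R$, a tuple counted by $\cN_u(G)$, multiplied by $\sqrt N$ and completed by conjugation, is a tight configuration of at most $2k$ points. Each configuration arises from boundedly many tuples, so Lemma \ref{le:tight} gives $\E\,\cN_u(G)=O(1)$.

By Theorem \ref{th:compare}, the moments of $\Xi_N(\phi)$ for $X$ and for $G$ differ by $O(N^{-\frac14+\epsilon})$. By Proposition \ref{pr:gauss} they converge to the moments of $\Xi(\phi)$. This variable has finite exponential moments, so $\Xi_N(\phi)\to\Xi(\phi)$ in distribution for every such $\phi$. This proves Theorem \ref{th:poisson}.

By (F1), the spectrum lies in a fixed disc $|z|\leq C$ with probability tending to one. On this event, $N^{\frac34}\delta_N>s$ exactly when $\Xi_N$ has no atom in the compact set $\{|\mu|\leq C,\ |\omega|\leq s^2\}$. Almost surely $\Xi$ has no atom on the boundary of this set. The expected numbers of points of $\mathcal P_\R$ and $\mathcal P_\C$ in the set are
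\[
\frac{2\cdot2s^2}{4\sqrt{2\pi}}=\frac{s^2}{\sqrt{2\pi}},\qquad\frac{1}{4\pi^2}\cdot\frac\pi2\cdot\pi s^4=\frac{s^4}8,
\]
which gives \eqref{gaplaw}.
\end{proof}

\appendix
\section{Almost orthogonality of matrix powers}
Here we prove the estimate used in Lemma \ref{le:Z}. Again $X$ stands for $X_t$.

\begin{lemma}\label{le:krylov}
Fix $\nu$. With overwhelming probability, for all sets $J$ with $|J|\leq2N^{\frac14}$ and all $b_0,\ldots,b_\nu\in\C^J$, we have $\max_j|b_j|\leq2\,|\sum_{j=0}^\nu X^jb_j|$.
\end{lemma}

\begin{proof}
Let $M=(X^j)^{\mathrm T}X^{j'}$ with $j,j'\leq\nu$. The derivative $\partial_{pq}M_{ab}$ is a sum of boundedly many terms $U_{ap}U'_{qb}$ or $U_{aq}U'_{pb}$, where $U,U'$ are words in $X$ and $X^{\mathrm T}$. Hence $\sum_{p,q}|\partial_{pq}M_{ab}|^2\leq C(1+\|X\|)^{4\nu}$. Each term of a higher derivative $\partial_{pq}^lM_{ab}$ still contains a factor $U_{ap}$ or $U_{aq}$, so the corresponding sum is at most $CN(1+\|X\|)^{4\nu}$.

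Resampling an entry changes it by an amount $\prec N^{-\frac12}$. By Taylor's formula, the squares of the resulting changes in $M_{ab}$, summed over the entries, are $O(N^{-1+\epsilon})$ in every $L^p$, $p<\infty$. The moment form of the Efron--Stein inequality \cite{BBLM05} bounds $\|M_{ab}-\E M_{ab}\|_{2p}^2$ by $C_p$ times the $L^p$ norm of this sum. Thus $|M_{ab}-\E M_{ab}|\prec N^{-\frac12}$.

For $a\neq b$, exchangeability gives $|\E M_{ab}|^2\leq\E\|M\|_\HS^2/(N^2-N)=O(N^{-1})$. Also $\E M_{aa}=N^{-1}\E\,\mathrm{Tr}\,M\to\delta_{jj'}$ by the moment method. Indeed, the limit counts the non-crossing pairings of the word $(X^{\mathrm T})^jX^{j'}$ that match each $X$ with an $X^{\mathrm T}$. So the Gram matrix of the vectors $X^je_a$, $a\in J$, $j\leq\nu$, differs from the identity by $o(1)+O(|J|N^{-\frac13})=o(1)$ in operator norm, simultaneously for all $J$.
\end{proof}

\section{The operator $\Omega$ near multiple eigenvalues}
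In this appendix $N$ and $f$ are fixed, and constants may depend on them. For a real matrix $X$ with smallest eigenvalue gap $\delta(X)$, put
\[
H(X)=C(1+\|X\|)^C\log(2+1/\delta(X)).
\]
The last factor is bounded by a multiple of $\log(2+\|X\|)+|\log|\mathrm{disc}(X)||$, where the discriminant is a non-zero polynomial in the entries. So $H$ is integrable against every Schwartz function.

\begin{lemma}\label{le:nosing}
The distribution $\Omega F$ is a function bounded in modulus by $H$. In particular it is given almost everywhere by \eqref{OmegaF}.
\end{lemma}

\begin{proof}
For $0<\epsilon\leq1$ let $F_\epsilon$ be obtained from \eqref{girko} by replacing $L$ with $\chi(L)$, where $\chi(y)=\frac12\log(e^{2y}+\epsilon^2)$. Then $F_\epsilon$ is smooth in $X$, and $F_\epsilon\to F$ pointwise and locally boundedly as $\epsilon\to0$. It suffices to show that $|\Omega F_\epsilon|\leq H$ uniformly in $\epsilon$.

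Write $P(z)=\det(z-X)$. Evaluated at $L(z)$, the derivatives of $\chi$ are
\[
\chi'=\frac{|P|^2}{|P|^2+\epsilon^2},\qquad\chi''=\frac{2\epsilon^2|P|^2}{(|P|^2+\epsilon^2)^2},
\]
and both lie in $[0,1]$. On the disc $|z-\lambda_p|\leq\delta(X)/2$ we have $|P(z)|\asymp|P'(\lambda_p)||z-\lambda_p|$. So the integral of $\chi''|z-\lambda_p|^{-2}$ over this disc is at most $C\int_0^\infty y(1+y^2)^{-2}dy$. Using $\chi''\leq1$ outside the disc, we get
\begin{equation}\label{chi}
\int_{|z|\leq R}\frac{\chi''}{|z-\lambda_p|^2}\,dz\leq C\log(2+1/\delta(X)).
\end{equation}

By \eqref{radial} we have $\Omega L(z)=-\mathrm{Re}\big(\sum_p\lambda_p/(\lambda_p-z)\big)^2$. The chain rule then writes $\Omega\prod_a\chi(L(z_a))$ as a finite sum of products of functions of the separate variables $z_a$, with coefficients $O(\|X\|^2)$. Up to conjugation, each factor is $\chi(L)$ or $\chi'/(\lambda_p-z)$, with at most one exception. The integrals of the moduli of these factors are $O(\log(2+\|X\|))$.

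The exceptional factor is either bounded by $C\chi''\sum_p|z-\lambda_p|^{-2}$, or has the form $\chi'/((\lambda_p-z)(\lambda_q-z))$. The first case is covered by \eqref{chi}. In the second case with $p\neq q$, the integral of the modulus is at most $C\log(2+1/\delta(X))$. If $p=q$, we write $(\lambda_p-z)^{-2}=\partial_z(\lambda_p-z)^{-1}$ and integrate by parts. There is no contribution from $z=\lambda_p$, where $\chi'$ vanishes to second order. The derivative falls either on the smooth function $\psi$ or on $\chi'$. Since $|\partial_z\chi'|\leq\chi''\sum_q|z-\lambda_q|^{-1}$, we may apply \eqref{chi} once more. This proves $|\Omega F_\epsilon|\leq H$.
\end{proof}

\end{document}
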